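\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \hfill\rule{0.5em}{0.5em}\medskip}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Pinning of lattice interfaces by a sparse defect plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an interface in $\ZZ^d$, $d\ge3$, attracted by an arbitrary deterministic set of weakened bonds crossing a hyperplane. We prove that these defects, however weak, lower the surface tension if and only if they have positive lower density. We treat the Ising model at every subcritical temperature. We also treat minimal surfaces in an i.i.d.\ environment bounded away from zero and infinity, for which this answers the higher-dimensional analogue of the slow bond problem.
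\end{abstract}

\bigskip

Most of what is known about the localization of rough interfaces has been proved for effective models, in which the interface is the graph of a function with an explicit convex energy. Such models leave out overhangs, the fluctuations of the two surrounding phases, and usually the impurities of the medium. One would like to know that their predictions survive when these are put back. In the plane this can often be checked, thanks to a renewal structure or an exact solution. From dimension three on there is no such tool, and even the size of the fluctuations of the interface is unknown. In this paper we show that one basic prediction can be established without knowing it.

The prediction is that an arbitrarily weak attraction to a hyperplane pins the interface. For gradient models with uniformly convex interaction this is well understood \cite{DV,BV}. Janvresse, de la Rue and Velenik \cite{JRV} proved that the potential may even be diluted in an arbitrary deterministic way: in dimensions\footnote{As in \cite{JRV}, dimension $d_1+d_2$ refers to a $d_1$-dimensional object with $d_2$ transverse directions.} $1+1$, $1+2$ and $2+1$, pinning holds exactly when the potential has positive lower density. They were motivated by the localization of a directed object along a favourable region of a random medium.

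For microscopic models, the results we know of concern one-dimensional objects. A weak defect line pins the interface of the planar Ising model, by a computation of Abraham \cite{Ab}, and that of the planar Potts model, by a theorem of Ott and Velenik \cite{OV}; see also \cite{FIV}. With bulk disorder the question becomes the slow bond problem, solved by Basu, Sidoravicius and Sly \cite{BSS} for two integrable models. For $d\ge3$, the interface is known to be localized without any defect in some regimes: below the critical temperature of $\ZZ^{d-1}$ for the Ising model \cite{Do,vB}, and for $d\ge4$ and weak disorder for minimal surfaces \cite{BGP}. In $\ZZ^3$, however, the Ising interface is expected to be rough near the critical temperature, and minimal surfaces are expected to have power-law fluctuations \cite{HH}. Scaling arguments \cite{LF} predict that a weak defect plane pins them nonetheless. To our knowledge this had not been proved in either case, even for an undiluted plane.

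Let $d\ge3$, $\Lambda_N=\{1,\dots,N\}^{d-1}$ and $B_{N,H}=\Lambda_N\times\{1-H,\dots,H\}$. The last coordinate of a site is its \emph{height}. Fix $\eta\in(0,1)$ and $\omega\in\{0,1\}^{\mathbb N^{d-1}}$, and let $e_i$ be the edge joining $(i,0)$ to $(i,1)$. Given couplings $J_e$ on the edges of $\ZZ^d$, we set
\[
J^\omega_{e_i}=(1-\eta\omega_i)J_{e_i},\qquad J^\omega_e=J_e\ \text{ for all other edges}.
\]
The edges $e_i$ with $\omega_i=1$ are the \emph{defects}. We consider spins $\sigma_x=\pm1$ in $B_{N,H}$, and write $\sigma_e=\sigma_x\sigma_y$ for $e=\{x,y\}$. Outside the box, the spins are either all $+1$, or given by the Dobrushin boundary condition: $+1$ at positive heights and $-1$ elsewhere. Sums over $e$ run over the edges meeting the box.

Our first model is the \emph{Ising interface}. Here $J\equiv1$, and $\beta$ is any inverse temperature larger than the critical value $\beta_c(d)$. The free energy of the interface is
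\begin{equation}\label{ising}
F^\omega_{N,H}=\log\frac{Z^+}{Z^\pm},
\end{equation}
where $Z^+$ and $Z^\pm$ are the sums of $\exp(\beta\sum_eJ^\omega_e\sigma_e)$ with plus and Dobrushin boundary conditions.

Our second model is the \emph{minimal surface in a random environment}. Here the $J_e$ are i.i.d., with an arbitrary law supported in an interval $[J_-,J_+]\subset(0,\infty)$, and
\begin{equation}\label{cut}
F^\omega_{N,H}=\min_\sigma\sum_eJ^\omega_e\,\ind_{(\sigma_e=-1)},
\end{equation}
with Dobrushin boundary condition. This is the ground state energy of a domain wall in the random-bond ferromagnet. It is also the minimal cut in Kesten's higher-dimensional version of first-passage percolation \cite{Ke}.

We write $F^\omega_N=F^\omega_{N,N}$, and omit $\omega$ when there are no defects. The expectation $\EE$ is over $J$, and plays no role in the first model. The surface tension is $\tau=\lim_N|\Lambda_N|^{-1}\EE F_N$, and we say that the defects \emph{pin} the interface if they lower it strictly. The two statements below hold for both models and all $d\ge3$.

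\begin{theorem}\label{main}
Let $\delta,\eta\in(0,1)$. There exist $c_0>0$ and $N_0$ such that, for all $N\ge N_0$ and all $\omega$ satisfying
\[
\sum_{i\in\Lambda_N}\omega_i\ge\delta|\Lambda_N|,
\]
we have
\[
\EE F^\omega_N\le(\tau-c_0)|\Lambda_N|.
\]
\end{theorem}

\begin{corollary}\label{cor}
For every $\eta\in(0,1)$,
\begin{equation}\label{pinned}
\limsup_{N\to\infty}|\Lambda_N|^{-1}\EE F^\omega_N<\tau
\end{equation}
if and only if
\begin{equation}\label{dense}
\liminf_{N\to\infty}|\Lambda_N|^{-1}\sum_{i\in\Lambda_N}\omega_i>0 .
\end{equation}
For minimal surfaces, this is also equivalent to $\liminf_N|\Lambda_N|^{-1}\mathcal N_N>0$ almost surely, where $\mathcal N_N$ is the least number of defects cut by a minimizer in $B_{N,N}$.
\end{corollary}

For the Ising model, \eqref{pinned} also has a meaning in terms of contacts, since
\[
F_N-F^\omega_N=\beta\int_0^\eta\sum_{i\in\Lambda_N}\omega_i\bigl(\langle\sigma_{e_i}\rangle^+_{\tilde\eta}-\langle\sigma_{e_i}\rangle^\pm_{\tilde\eta}\bigr)\,d\tilde\eta ,
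\]
and each difference is twice the probability that $e_i$ separates the two phases, in the sense of Step~3.6. We do not prove pathwise estimates for this model, and we do not treat random couplings at positive temperature.

An interface confined to a slab of width $w$ gains about $\delta\eta/w$ per unit area from the defects. The problem is to show that the confinement costs less. (Madras \cite{Mad} makes a similar reduction for lattice polymers.) We first prescribe a coarse picture of the interface. We know nothing about its shape, but there are few pictures, so one of them is cheap. All its horizontal translates are equally cheap. We then sort the translates in increasing order, site by site. In a ferromagnet this does not increase the total cost, and the sorted pictures are flat.

Some ingredients are borrowed. Rearrangements of this kind produce plane-like minimizers in periodic media \cite{CL,CT}. Balancing the entropy of a coarse description against concentration is Alexander's method in first-passage percolation \cite{Al}. Steps~2.1 and~2.2 use lattice versions of classical arguments of De Giorgi, see \cite{Mag}. The results on the Ising model that we need are stated in Step~3.1.

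\medskip
\begin{proof}[Proof of Theorem~\ref{main}]
\textsc{Step 1.} We reduce the problem to a periodic slab. Put $n=|\Lambda_N|$. Positive constants $c,C$ depend only on $d,\beta,J_\pm$, and $N$ is always taken large after all other parameters have been fixed.

The free energy can only increase when a coupling is increased, or when spins are frozen at their Dobrushin values (at $+1$ in $Z^+$). This is clear for \eqref{cut}, and follows from \eqref{FK} below for \eqref{ising}. In particular we may assume $\eta\le1/2$. Also, modifying $j$ edges changes the free energy by at most $Cj$.

Freezing all spins outside a family of translates of $B_{H,H}$, separated by walls of thickness one, gives
\[
\limsup_N n^{-1}\EE F_{N,H}\le H^{1-d}\,\EE F_H+C/H .
\]
Since $F_N\le F_{N,H}$ for $H\le N$, the limit $\tau$ exists.

Let $\TT=(\ZZ/N\ZZ)^{d-1}$. For a finite interval $I\subset\ZZ$, let $\FF_I$ be the free energy of the interface in $\TT\times I$, without defects, with plus spins above $I$ and minus spins below. For fixed $I$, the lateral boundary condition only contributes $O(N^{d-2})$. Hence
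\begin{equation}\label{tau}
\lim_{|I|\to\infty}\limsup_N\frac{\EE\FF_I}n=\tau,
\qquad
\liminf_N\frac{\EE\FF_I}n\ge\tau\quad\text{for every }I .
\end{equation}
It is enough to find $c_1>0$ and an integer $H$, depending on $\delta$ and $\eta$, with the following property.
\begin{quote}
$(*)$ If $N$ is a large multiple of $H$ and $\omega$ has density at least $\delta$ on $\TT$, then some translate of the defects, placed inside some $\TT\times I$ with $|I|\le H$, gives an expected free energy at most $(\tau-c_1)n$.
\end{quote}
Indeed, we translate the defects back to their original position, change the lateral boundary condition, and release the spins outside the slab. For general $N$, we first discard $O(N^{d-2})$ columns and use $(*)$ with $\delta/2$.

\smallskip
\textsc{Step 2.} We start with minimal surfaces. We identify a configuration with its set $A\subset\TT\times\ZZ$ of minus spins, and call $A$ \emph{admissible} if it contains all sites below $I$ and none above. Its energy is the total weight $J(\partial A)$ of its edge boundary.

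\smallskip
\textsc{Step 2.1.} Let $A$ be a minimizer. Comparison with a flat surface gives $|\partial A|\le C_0n$, where $C_0=J_+/J_-$. We need two more deterministic properties.

First, $\partial A$ is connected, two edges being linked if they lie on a common unit square. The argument is that of \cite{Ti}. A component $\Gamma$ of $\partial A$ meets every square in an even number of edges. Modulo $2$, every cycle is a sum of squares and of cycles lying above $I$. Thus $\Gamma$ meets every cycle evenly, and is the boundary of a set. Some component meets a given vertical line an odd number of times, and so bounds an admissible set. By minimality, it is all of $\partial A$.

Second, let $B(x,\ell)$ be the cube of radius $\ell$ centred at $x$. For $1\le\ell\le N/4$,
\begin{equation}\label{density}
B(x,\ell)\text{ contains at least $c\ell^d$ sites with the same spin as $x$.}
\end{equation}
Suppose for instance that $x\in A$. The bound is clear if $B(x,\ell/2)$ contains a site below $I$. Otherwise let $v(j)=|A\cap B(x,j)|$. For $j\le\ell/2$, removing $A\cap B(x,j)$ from $A$ creates at most $v(j+1)-v(j)$ boundary edges. By minimality it destroys at most $C_0$ times as many. The isoperimetric inequality gives
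\[
v(j)^{(d-1)/d}\le(1+C_0)\bigl(v(j+1)-v(j)\bigr),
\]
and \eqref{density} follows by induction from $v(0)=1$.

Tile $\TT\times\ZZ$ by cubes of side $R$, where $R$ is fixed and divides $N$. A cube is \emph{touched} if it meets an edge of $\partial A$. By \eqref{density} and the relative isoperimetric inequality, the concentric cube of side $3R$ then contains at least $cR^{d-1}$ edges of $\partial A$. So there are at most $CnR^{1-d}$ touched cubes. They form a connected family, diagonal neighbours being allowed.

\smallskip
\textsc{Step 2.2.} We show that at some scale, $A$ is nearly a half-space in most touched cubes. This is what makes the argument work in the borderline case $d=3$. For a cube $Q$, let $\mathbf v(Q)=\sum_{x\in Q}\nabla\ind_A(x)\in\mathbb R^d$, where $\nabla$ is the forward discrete gradient.

We claim that for each $\kappa>0$ there is an integer $L\ge1/\kappa$ with the following property. Let $Q$ have side $R\in L\mathbb N$, and divide it into $L^d$ equal cubes $q$. If at most $R^{d-1}/\kappa$ edges of $\partial A$ meet $Q$, and if
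\[
X(Q):=\sum_q|\mathbf v(q)|-|\mathbf v(Q)|\le R^{d-1}/L
\]
(with Euclidean norms), then $A$ agrees with a half-space on all but $\kappa R^d$ sites of $Q$.

Otherwise, take counterexamples with $L\to\infty$, replace sites by unit cubes, and rescale $Q$ to $(0,1)^d$. The perimeters are bounded, so a subsequence converges in $L^1$ to a set $E$. Choose unit vectors $\mathbf u$ with $\mathbf u\cdot\mathbf v(Q)=|\mathbf v(Q)|$; we may assume that they converge too. Then $X(Q)=\sum_q(|\mathbf v(q)|-\mathbf u\cdot\mathbf v(q))$, and the Cauchy--Schwarz inequality gives
\[
\sum_q\bigl|\mathbf v(q)-|\mathbf v(q)|\mathbf u\bigr|\le\Bigl(2X(Q)\sum_q|\mathbf v(q)|\Bigr)^{1/2}=o(R^{d-1}).
\]
Testing against smooth functions, we see that the gradient of $\ind_E$ in $(0,1)^d$ is a fixed vector times a nonnegative measure. Hence $E$ is the trace of a half-space, possibly empty or full. This contradiction proves the claim.

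Let $p=\lceil L/\kappa\rceil$, suppose that $L^p$ divides $N$, and use nested tilings of sides $1,L,\dots,L^p$. The sum $P(R)=\sum_Q|\mathbf v(Q)|$ over the cubes of side $R$ is nonincreasing in $R$, and $P(1)\le C_0n$. So there is $R\in\{L,\dots,L^p\}$ with
\[
\sum_QX(Q)=P(R/L)-P(R)\le C_0\kappa n/L .
\]
At this scale, the claim applies to all cubes but at most $C\kappa nR^{1-d}$, which we call \emph{exceptional}.

Now fix $\gamma\in(0,1/2)$, to be chosen later, and take $\kappa=c\gamma^d$ with $c$ small. Allowing $C\kappa R^d$ errors instead of $\kappa R^d$, we can take the half-space of each cube from a fixed list of $\gamma^{-C}$ half-spaces. By \eqref{density}, it then gives the correct spin at every site of the cube whose sup-distance to the bounding hyperplane and to the boundary of the cube exceeds $\gamma R$.

Declare \emph{unknown} the other sites of the touched cubes, as well as all sites of the exceptional cubes. Let $S^-$ be $A$ with the unknown sites removed, and $S^+$ be $A$ with them added. We call $(R,S^-,S^+)$ the \emph{picture} of $A$. As $\gamma R\ge1$,
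\begin{equation}\label{gap}
S^-\subset A\subset S^+,\qquad|S^+\setminus S^-|\le C\gamma Rn .
\end{equation}
A picture is determined by the connected family of touched cubes, one of $\gamma^{-C}+1$ symbols for each of them, and the spin of each component of untouched cubes. There are at most $2d$ such components per touched cube. The number of connected families of $j$ cubes containing a given cube is at most $e^{Cj}$. So, for large $N$, the number of possible pictures of scale $R$ is at most
\begin{equation}\label{count}
\exp\bigl(C\log(1/\gamma)\,nR^{1-d}\bigr).
\end{equation}
Note that $L$, $p$ and the constants do not depend on $I$.

\smallskip
\textsc{Step 2.3.} We now find a deterministic picture which is cheap to impose. We use Talagrand's inequality for concave Lipschitz functions of bounded independent variables \cite{Ta}. If $G$ is the minimum of $J(\Gamma)$ over a fixed nonempty family of sets $\Gamma$, each with at most $Cn$ edges, it gives
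\begin{equation}\label{tal}
\PP(|G-\EE G|\ge u)\le Ce^{-cu^2/n}.
\end{equation}

By \eqref{tau}, we can fix $I$ with $\EE\FF_I\le(\tau+L^{-p})n$. With probability at least $1/2$, we have $\FF_I\le\EE\FF_I+C\sqrt n$. By \eqref{count}, there is a deterministic picture $(R,S^-,S^+)$ which occurs together with this event with probability at least $\exp(-C\log(1/\gamma)nR^{1-d})$.

Let $\mathcal A$ be the family of admissible sets with $S^-\subset A\subset S^+$ and $|\partial A|\le C_0n$, and let $G=\min_{A\in\mathcal A}J(\partial A)$. When our picture occurs, $G=\FF_I$. Comparing with \eqref{tal} and using $d\ge3$, we get
\begin{equation}\label{cheap}
\EE G\le\EE\FF_I+\Delta n,\qquad\Delta=\frac{C\sqrt{\log(1/\gamma)}}R .
\end{equation}

\smallskip
\textsc{Step 2.4.} For each horizontal translation $v\in\TT$, let $A_v$ minimize the energy in the translated family $\mathcal A+v$. All these sets live in the same environment, and each has expected energy $\EE G$. We sort them by setting
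\[
U(x)=\sum_{v\in\TT}\ind_{A_v}(x),\qquad A^{(j)}=\{x:U(x)\ge j\},\quad1\le j\le n .
\]
The sets $A^{(j)}$ are admissible, and
\[
\sum_jJ(\partial A^{(j)})=\sum_{e=\{x,y\}}J_e|U(x)-U(y)|\le\sum_vJ(\partial A_v).
\]
So the numbers $\EE J(\partial A^{(j)})-\EE\FF_I$ are nonnegative, and their average is at most $\Delta n$.

Let $n^\pm(z)$ be the number of sites of $S^\pm$ at height $z$. Every site $x$ of this layer satisfies $n^-(z)\le U(x)\le n^+(z)$. Call the layer \emph{full} for $j$ if $j\le n^-(z)$, \emph{empty} if $j>n^+(z)$, and \emph{undecided} otherwise. This classification is deterministic. Full layers are contained in $A^{(j)}$, and empty layers are disjoint from it. By \eqref{gap}, the number of undecided layers is at most $C\gamma R$ on average over $j$.

By Markov's inequality, some $j$ has at most $3C\gamma R$ undecided layers and satisfies $\EE J(\partial A^{(j)})\le\EE\FF_I+3\Delta n$. Take its lowest empty layer and the highest full layer below that one, and let $I'$ be the interval that they span. Then $|I'|\le C\gamma R$. Filling $A^{(j)}$ below $I'$ and emptying it above $I'$ only removes boundary edges.

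In every column, the resulting surface cuts a vertical edge inside $I'$. So there is a deterministic level in $I'$ at which it cuts, in expectation, at least $\delta n/|I'|$ of the columns with $\omega_i=1$. With the defects placed at this level, the expected minimal energy in $\TT\times I'$ is at most
\[
\Bigl(\tau+L^{-p}+3\Delta-\frac{\eta\delta J_-}{C\gamma R}\Bigr)n
\le\Bigl(\tau-\frac1R\Bigl[\frac{c\eta\delta}\gamma-C\sqrt{\log(1/\gamma)}\Bigr]\Bigr)n .
\]
We choose $\gamma$ so small that the square bracket exceeds $1$. This proves $(*)$ with $c_1=L^{-p}$.

\smallskip
\textsc{Step 3.} We turn to the Ising model. Pictures will now be imposed by weak magnetic fields. These also act on the bulk of the two phases, so we confine the interface gradually, halving the width at each stage.

\smallskip
\textsc{Step 3.1.} We collect the tools; see \cite{Gr} for the standard properties of random-cluster measures. For a field $h$ on $\TT\times I$, let $Z^+(h)$ and $Z^\pm(h)$ be the partition functions with the additional weight $e^{h\cdot\sigma}$, where $h\cdot\sigma=\sum_xh_x\sigma_x$.

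Contract the sites above $I$ to a vertex $g^+$, and those below $I$ to a vertex $g^-$. Join each $x$ to $g^{\mathrm{sign}(h_x)}$ by a \emph{field edge}. Let $\phi$ be the random-cluster measure with cluster weight $2$ in which $g^+$ and $g^-$ are wired together. Its parameters are $1-e^{-2\beta J_e}$ on lattice edges and $1-e^{-2|h_x|}$ on field edges. If $D$ is the event that no open path joins $g^+$ to $g^-$, then
\begin{equation}\label{FK}
\FF(h):=\log\frac{Z^+(|h|)}{Z^\pm(h)}=-\log\phi(D).
\end{equation}
Since $D$ is decreasing, $\FF(h)$ is nondecreasing in the couplings, and in each $|h_x|$ when the signs are fixed. In particular $\FF(h)\ge\FF(0)=\FF_I$.

Put $\nu=\phi(\,\cdot\mid D)$. Giving spin $\pm1$ to the cluster of $g^\pm$, and independent fair spins to the other clusters, produces the Ising measure associated with $Z^\pm(h)$. We write $\nu$ for this joint law too.

By the FKG inequality, the mixed second derivatives of $\log Z^\pm$ are nonnegative. Therefore $Z^\pm(h)Z^\pm(h')\le Z^\pm(h\wedge h')Z^\pm(h\vee h')$. Any finite family of fields $h_v$ can be sorted by repeating this operation on pairs, so
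\begin{equation}\label{sort}
\prod_vZ^\pm(h_v)\le\prod_jZ^\pm(h^{(j)}),
\end{equation}
where $h^{(j)}(x)$ is the $j$-th largest of the values $h_v(x)$.

We use two theorems on the random-cluster measure without field or defects, valid for all $\beta>\beta_c$. Let $Q\subset Q'$ be concentric cubes of sides $\ell$ and $3\ell$. Diameters are measured in the sup norm.
\begin{itemize}
\item[(P)] (Pisztora \cite{Pi}, Bodineau \cite{Bo}.) For every boundary condition on $Q'$, with probability at least $1-Ce^{-c\ell}$, the configuration restricted to $Q$ has a cluster joining opposite faces, and no other cluster of diameter at least $\ell/10$.
\item[(M)] (Duminil-Copin, Goswami and Raoufi \cite{DGR}.) The probabilities that a given edge of $Q$ is open, for free and wired boundary conditions on $Q'$, differ by at most $Ce^{-c\ell}$.
\end{itemize}
By monotone coupling, (M) extends to the total variation distance in $Q$ and to all boundary conditions. So the infinite-volume measure is unique, and its percolation probability is the spontaneous magnetization $m>0$. By (P), the diameter of its finite clusters has an exponential tail. Its infinite cluster is not contained in a slab. Comparison with free boundary conditions therefore shows that, for fixed $I$ and large $N$,
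\begin{equation}\label{mlow}
\langle\sigma_x\rangle^+_h\ge0.9\,m\qquad\text{for all }x\in\TT\times I\text{ and all }h\ge0 .
\end{equation}

\smallskip
\textsc{Step 3.2.} We describe the spins in a slab by a coarse pattern of phases. Let $M$ be a large power of $2$ dividing $N$, and let $r$ and $K$ be powers of $2$ with
\[
(\log M)^2\le r<2(\log M)^2,\qquad\sqrt M\le K\le M .
\]
Let $\Sigma$ be a slab of $M$ layers, so that $|\Sigma|=Mn$. Let $\Sigma'$ be $\Sigma$ with $10r$ layers added on each side, and assume $\Sigma'\subset\TT\times I$. Consider a field $h=\eps s$, where $\eps\le M^{-1/2}$, and $s=\pm1$ on $\Sigma$ and $s=0$ elsewhere.

Let $k$ be the relative entropy of $\nu$ with respect to $\phi$, both restricted to the lattice edges of $\Sigma'$. Then $k\le\FF(h)$, and every function $Y$ of these edges satisfies
\begin{equation}\label{ent}
\nu[Y]\le k+\log\phi[e^Y].
\end{equation}
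A \emph{pattern} is a function $t:\Sigma\to\{\pm1\}$ which is constant on each cube of a fixed tiling of $\Sigma$ by cubes of side $K$; we extend it by $0$. We claim that if $\FF(h)\le(\tau+1)n$, there is a random pattern $\hat t$ such that, both for $f=s$ and for $f=\hat t$,
\begin{equation}\label{phases}
\bigl|\nu[f\cdot(\sigma-m\hat t\,)]\bigr|\le Cr^d\bigl(Kk+\sqrt M\,n\bigr).
\end{equation}

Call $x\in\Sigma$ \emph{long} if its cluster of lattice edges has diameter at least $r/2$, and let $\chi_x$ be the indicator of this event. Subdivide the tiling into \emph{cells} of side $r$. A cell is \emph{good} if the event in (P) occurs both for the cell and for the concentric cube of side $5r$, and \emph{bad} otherwise. A good cell contains long sites, and these are connected to each other and to all long sites of the adjacent cells.

Label a good cell by the common spin of its long sites, and a bad cell by $+1$. Adjacent good cells have the same label. On each cube of side $K$, let $\hat t$ be the majority label, with ties resolved as $+1$.

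Under $\phi$, a field edge is closed with probability at least $e^{-2\eps}$, given all other edges. In a cube of side at most $15r$, the field thus changes conditional probabilities by a factor $\exp(O(\eps r^d))$. It follows from (P) and (M) that
\begin{equation}\label{local}
\phi(\text{a given cell is bad}\mid\cdot\,)\le Ce^{-cr},\qquad|\phi[\chi_x\mid\cdot\,]-m|\le Cr^dM^{-1/2},
\end{equation}
where we condition on the configuration outside a cube of side $15r$ around the cell or the site. We now bound the contributions of the three terms in
\[
\sigma_x-m\hat t_x=(1-\chi_x)\sigma_x+\chi_x(\sigma_x-\hat t_x)+(\chi_x-m)\hat t_x .
\]

For the first term, condition on all edges and on the spins of the long sites, which determines $f$. A lattice cluster of diameter less than $r/2$ has a fair spin unless it carries an open field edge. By FKG, a field edge is open with $\nu$-probability at most $2\eps$. The contribution is at most $2\eps r^d|\Sigma|\le2r^d\sqrt M\,n$.

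For the second term, let $b$ be the number of bad cells. By the isoperimetric inequality in a cube, at most $C(K/r)b$ cells have a label different from $\hat t$. Hence $\sum_x\chi_x|\sigma_x-\hat t_x|\le CKr^{d-1}b$. Split the cells into $C$ classes, within each of which the surrounding cubes of side $15r$ are disjoint. Then \eqref{local} and H\"older's inequality give $\log\phi[e^{cb}]\le C|\Sigma|e^{-cr}$. By \eqref{ent}, $\nu[b]\le C(k+|\Sigma|e^{-cr})$. This suffices, since $KMe^{-cr}\le1$ for large $M$.

For the third term, split the sites in the same way into $Cr^d$ classes. For deterministic signs $a_x$, Hoeffding's lemma, \eqref{local} and H\"older's inequality give
\[
\log\phi\Bigl[\exp\Bigl(M^{-1/2}\sum_{x\in\Sigma}a_x(\chi_x-m)\Bigr)\Bigr]\le Cr^dn .
\]
The function $a=\pm f\hat t$ takes at most $2^{n+1}$ values, because $|\Sigma|/K^d\le n$. Applying \eqref{ent} to the maximum over these values bounds the contribution by $\sqrt M(k+Cr^dn)\le Cr^d\sqrt M\,n$. This proves \eqref{phases}.

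We also record an upper bound. A site connected to $g^+$ or $g^-$ is either long or within distance $r$ of an open field edge. So \eqref{local} gives, for every $\eps\le M^{-1/2}$,
\begin{equation}\label{mup}
\langle\sigma_x\rangle^+_{\eps\ind_\Sigma}\le m+Cr^dM^{-1/2},\qquad x\in\Sigma .
\end{equation}

\smallskip
\textsc{Step 3.3.} We now confine the interface. Let $w$ be a large power of $2$, to be chosen later, and set
\[
\zeta=w^{-3/2},\qquad\alpha=1/30,\qquad\eps_M=\zeta M^{\alpha-1}.
\]
By \eqref{tau}, there is $H_0$ such that an interval of length $2H_0$ has free energy at most $(\tau+\zeta/2)n$. Choose a power of two $M_0\ge\max(w,2H_0)$ with $4H_0\eps_{M_0}\le\zeta/2$. From now on $I=\{1-M_0,\dots,M_0\}$, and $N$ is a large multiple of $2M_0$. In particular $\FF(0)\ge(\tau-\zeta)n$.

For $M=M_0,M_0/2,\dots,w$, we construct nested slabs $\Sigma_M$ of $M$ layers, and signs $s_M$ on $\Sigma_M$ which depend only on the height. Writing $\overline{s}_M$ for the average of $s_M$ on $\Sigma_M$, we require
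\begin{equation}\label{inv}
\FF(\eps_Ms_M)\le(\tau+\zeta+7\zeta\theta_M)n,\qquad|\overline s_M|\le10\,\theta_M/m ,
\end{equation}
where $\theta_M=\sum_{j\ge1}(2^jM)^{-\alpha}$. We take $w$ so large that these two bounds are at most $(\tau+2\zeta)n$ and $1/2$.

Let $\Sigma_{M_0}$ be the central slab, with $s_{M_0}=+1$ on its upper half and $-1$ on its lower half. To check \eqref{inv}, freeze the spins outside the $2H_0$ central layers. Removing the remaining field then changes the free energy by at most $4H_0\eps_{M_0}n$.

Suppose that \eqref{inv} holds for some $M>w$, and drop the index $M$. Take $K$ with $M^{9/10}\le K<2M^{9/10}$. By \eqref{phases},
\[
\nu[\hat t\cdot\sigma]\ge m|\Sigma|-M^{1-2\alpha}n .
\]
By Jensen's inequality, the sum over all patterns satisfies
\[
\sum_t\frac{Z^\pm(\eps s+3\eps t)}{Z^\pm(\eps s)}\ge\nu\bigl[e^{3\eps\hat t\cdot\sigma}\bigr]\ge\exp\bigl(3\eps m|\Sigma|-3\zeta M^{-\alpha}n\bigr).
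\]
Since $d\ge3$, the logarithm of the number of patterns is at most $M^{-17/10}n\le\zeta M^{-\alpha}n$. So some $t$ satisfies
\begin{equation}\label{num}
\log Z^\pm(\eps s+3\eps t)\ge\log Z^\pm(\eps s)+3\eps m|\Sigma|-4\zeta M^{-\alpha}n .
\end{equation}
As $s$ depends only on the height, all horizontal translates of $t$ satisfy \eqref{num}. By \eqref{sort}, so does one of their order statistics. \emph{We may therefore assume that $t$ depends only on the height.}

Let $h=\eps s+3\eps t$. This field has the sign of $t$. Its modulus is $4\eps$ where $t=s$, and $2\eps$ on the set $V\subset\Sigma$ where $t\ne s$. Integrating \eqref{mlow} and then \eqref{mup}, we obtain
\begin{align*}
\log Z^+(|h|)&\le\log Z^+(4\eps\ind_\Sigma)-\eps m|V|\\
&\le\log Z^+(\eps\ind_\Sigma)+3\eps m|\Sigma|+3\zeta M^{-\alpha}n-\eps m|V| .
\end{align*}
Subtracting \eqref{num}, and using $\theta_{M/2}=\theta_M+M^{-\alpha}$, we get
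\[
\FF(h)+\eps m|V|\le\FF(\eps s)+7\zeta M^{-\alpha}n\le(\tau+\zeta+7\zeta\theta_{M/2})n .
\]
But $\FF(h)\ge\FF(0)\ge(\tau-\zeta)n$. Hence $|V|\le3M^{-\alpha}|\Sigma|/m$, and $|\overline t-\overline s|\le6M^{-\alpha}/m$.

Slide a window of $M/2$ layers from the lower half of $\Sigma$ to its upper half. The average of $t$ on the window changes by at most $4/M$ at each move, and the first and last averages have mean $\overline t$. So on some window it is within $4/M$ of $\overline t$. Let $\Sigma_{M/2}$ be this window, and $s_{M/2}$ the restriction of $t$ to it. Since $\eps_{M/2}\le2\eps$, monotonicity gives $\FF(\eps_{M/2}s_{M/2})\le\FF(h)$. This proves \eqref{inv} at scale $M/2$.

\smallskip
\textsc{Step 3.4.} From now on $M=w$, $\Sigma=\Sigma_w$ and $h=\eps s=\eps_ws_w$. We show that the slab carries a substantial part of the relative entropy. By convexity of $\log Z^\pm$, then \eqref{FK} and \eqref{mlow},
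\begin{align*}
\eps\,\nu[s\cdot\sigma]\ge\log\frac{Z^\pm(h)}{Z^\pm(0)}
&=\log\frac{Z^+(|h|)}{Z^+(0)}-\bigl(\FF(h)-\FF(0)\bigr)\\
&\ge(0.9\,m-3w^{-\alpha})\,\eps|\Sigma| .
\end{align*}
Now apply \eqref{phases} with $K=w$ and $f=s$. Patterns are then constant on columns, so $s\cdot\hat t\le|\overline s|\,|\Sigma|\le|\Sigma|/2$. Therefore
\[
(0.4\,m-3w^{-\alpha})\,wn\le Cr^d\bigl(wk+\sqrt w\,n\bigr).
\]
For $w$ large, we conclude that
\begin{equation}\label{k}
k\ge c\,n\,(\log w)^{-2d}.
\end{equation}

\smallskip
\textsc{Step 3.5.} We convert this entropy into a gain of free energy. Order all edges, starting with the lattice edges of $\Sigma'$. For a configuration $\xi$, let $p_e(\xi)$ and $q_e(\xi)$ be the probabilities that $e$ is open given the states of the earlier edges, under $\phi$ and $\nu$ respectively. Let $\mathrm{kl}(q,p)$ be the relative entropy of the Bernoulli law of parameter $q$ with respect to that of parameter $p$, and put $k_e=\nu[\mathrm{kl}(q_e,p_e)]\ge0$. By the chain rule,
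\[
\sum_ek_e=\FF(h),\qquad\sum_{e\subset\Sigma'}k_e=k .
\]
Multiply by $1-\eta'$ the couplings on a set $\mathcal E$ of lattice edges, where $\eta'\in(0,1)$, and denote the new quantities by primes. We claim that there is $\lambda=\lambda(\beta,\eta')<1$ such that
\begin{equation}\label{gain}
\FF'(h)\le\FF(h)-(1-\lambda)\sum_{e\in\mathcal E}k_e .
\end{equation}

If $\xi'\le\xi$ on the edges before $e$, the ratio $a_e=p'_e(\xi')/p_e(\xi)$ is at most $1$, by monotonicity. Moreover $a_e\le\lambda$ for $e\in\mathcal E$. Indeed, lowering the coupling of $e$ alone multiplies the odds that $e$ is open by a constant less than $1$, while $p_e\le1-e^{-2\beta}$.

Sample $\xi$ from $\nu$, edge by edge, and construct $\xi'$ at the same time by keeping each open edge $e$ with probability $a_e$. Then $\xi'\le\xi$, so $\xi'\in D$. Thus $-\log\phi'(D)$ is at most the relative entropy of the law of $\xi'$ with respect to $\phi'$. Given the past of both configurations, $e$ is open in $\xi'$ with probability $a_eq_e$. The chain rule and the joint convexity of $\mathrm{kl}$ give
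\[
\FF'(h)\le\sum_e\mathbf E\bigl[\mathrm{kl}(a_eq_e,a_ep_e)\bigr]\le\sum_e\mathbf E\bigl[a_e\,\mathrm{kl}(q_e,p_e)\bigr],
\]
where $\mathbf E$ is the expectation over $(\xi,\xi')$. This proves \eqref{gain}.

Now translate the defects by a uniform horizontal vector, and put their lower endpoints in a uniform layer of $\Sigma'$. Let $\mathcal E$ consist of all lattice edges incident to these endpoints. Each edge of $\Sigma'$ belongs to $\mathcal E$ with probability at least $\delta/(2w)$. By \eqref{inv}, \eqref{k} and \eqref{gain}, some translate satisfies
\[
\FF'(0)\le\FF'(h)\le\Bigl(\tau+2w^{-3/2}-\frac{c(1-\lambda)\delta}{w(\log w)^{2d}}\Bigr)n .
\]
Choosing $w$ large in terms of $\delta$ and $\eta'$, we obtain
\begin{equation}\label{site}
\FF'(0)\le(\tau-w^{-3/2})n .
\end{equation}

\smallskip
\textsc{Step 3.6.} In \eqref{site}, all edges of $\mathcal E$ are weakened, and not only the defects. We remove this discrepancy by a local modification in the manner of Aizenman and Grimmett \cite{AG}, using duplicated variables as in \cite{LP}. There is no field in this step, and all couplings lie in $[1/2,1]$.

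Let $\sigma$ and $\tilde\sigma$ be independent, with plus and Dobrushin boundary conditions, and let $\rho=\sigma\tilde\sigma$. The pair $(\sigma,\rho)$ has weight $\exp(\beta\sum_eJ_e(1+\rho_e)\sigma_e)$. Open each edge with $\sigma_e=\rho_e=1$ with probability $1-e^{-4\beta J_e}$, and close the others. Given $\rho$ and the edges, $\sigma$ equals $+1$ on the clusters meeting the boundary, and is independent and fair on the other clusters. Also, $\rho=+1$ on the top boundary and $\rho=-1$ on the bottom one. Writing $\mathbf P$ and $\mathbf E$ for this joint law, we get
\[
\frac{\partial\FF(0)}{\partial J_e}=\beta\,\mathbf E[\sigma_e(1-\rho_e)]=2\beta\,\mathbf P(\mathcal C_e).
\]
Here $\mathcal C_e$ is the event that one endpoint of $e$ is connected to the top and the other to the bottom.

Let $e$ and $f$ be edges sharing a vertex, away from the boundary. We claim that $\mathbf P(\mathcal C_f)\le C_2\mathbf P(\mathcal C_e)$, with $C_2=C_2(d,\beta)$. Take a cycle of length at most $6$ containing both edges. On $\mathcal C_f$, two disjoint open paths, from the top and from the bottom, first reach this cycle at distinct vertices. Close all edges incident to the cycle, except the last edges of these two paths. Then open the two disjoint arcs joining the arrival vertices to the endpoints of $e$, and give each arc the values of $(\sigma,\rho)$ on its path. The new configuration is allowed and belongs to $\mathcal C_e$. This map has bounded multiplicity and changes weights by a bounded factor, which proves the claim.

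Start from the couplings of \eqref{site}. Interpolate linearly, lowering the defects from $1-\eta'$ to $1-\eta$ and raising the other edges of $\mathcal E$ from $1-\eta'$ to $1$. The derivative of the free energy is at most
\[
2\beta\bigl(2dC_2\eta'-(\eta-\eta')\bigr)\sum_{e\text{ defect}}\mathbf P(\mathcal C_e),
\]
which vanishes for $\eta'=\eta/(1+2dC_2)$. With this choice, \eqref{site} implies $(*)$ with $c_1=w^{-3/2}$ and $H=2M_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Theorem~\ref{main} shows that \eqref{dense} implies \eqref{pinned}. The converse follows from $F_N-F^\omega_N\le C\sum_{i\in\Lambda_N}\omega_i$.

For minimal surfaces, \eqref{tal} applies to $F_N$ and, with constants depending on $\eta$, to $F^\omega_N$. By the Borel--Cantelli lemma, both are almost surely within $o(|\Lambda_N|)$ of their means. Evaluating the energy without defects at a minimizer of \eqref{cut} gives
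\[
F_N-F^\omega_N\le\eta J_+\,\mathcal N_N\le\eta J_+\sum_{i\in\Lambda_N}\omega_i ,
\]
and the last equivalence follows.
\end{proof}

\end{document}
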